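\documentclass[12pt]{article}
\usepackage[a4paper, total={6.5in, 10in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{natbib}
\usepackage{tikz}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{prp}{Proposition}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{\bf Exchangeable quantum arrays:\\ the incompleteness of quantum inflation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Quantum inflation tests whether a correlation can come from independent quantum sources by asking for an exchangeable array of copies of the experiment. The test is complete for tree networks, and its completeness in general was left open when it was introduced. We answer this question in the negative, already for commuting-operator models. We give an explicit five-party network correlation that passes every level of the test and violates a linear inequality valid for all quantum models. We then exhibit a causal structure with two sources and two relays for which no computable outer hierarchy of any kind is complete. On the positive side, we prove an Aldous--Hoover theorem for quantum arrays whose entries all commute.
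\end{abstract}

\section{Testing correlations from independent sources}

A basic task of causal inference is to decide whether an observed distribution can be produced by a given arrangement of independent latent sources. The compatible distributions form a non-convex set, and for quantum sources no bound on the dimension of the latent systems is available. One therefore looks for a sequence of computable necessary conditions. The sequence is called \emph{complete} if it eventually rejects every distribution that is not a limit of compatible ones.

The main general method is \emph{inflation} \citep{wsf}. If a model exists, each source can be replaced by a sequence of independent copies, and each party can be imagined to measure any selection of copies. The result is an array that is exchangeable separately in the copies of each source. For classical sources, the existence of such an array is also sufficient for compatibility \citep{nw}, in line with the representation theorem of \cite{aldous} and \cite{hoover}. Quantum inflation was introduced by \cite{wolfe}, who left its completeness open.

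The question requires a choice of quantum model. With finite-dimensional systems, no complete hierarchy exists even for one source and two parties \citep{ji}. With commuting operators, that scenario has the complete hierarchy of \cite{npa}. The open problem thus concerns models with commuting operators within each source, and for these the evidence has been positive. \cite{lgg} obtained a complete hierarchy for general causal structures under a prescribed bound on the Schmidt rank of the observables. \cite{lg} proved that inflation is complete for the bilocal network with no such bound, and \cite{xkr} extended this to all tree networks.

Our main contribution is to show that completeness fails in general, for two unrelated reasons. First, exchangeability cannot tell ordinary subsystems from fermionic ones. This makes inflation incomplete for the network in Figure~\ref{fig:structures}(a) (Theorem~\ref{thm:theta}). Second, independence of two sources can force a tensor-product structure on an arbitrary nonlocal game. As a result, the causal structure in Figure~\ref{fig:structures}(b) admits no complete hierarchy at all (Theorem~\ref{thm:nogo}), so a restriction such as the Schmidt-rank bound of \cite{lgg} cannot be avoided. We also show that the classical representation theory does extend to quantum arrays in which all distinct entries commute (Theorem~\ref{thm:AH}).

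\begin{figure}[t]
\centering
\begin{tikzpicture}[p/.style={circle,draw,minimum size=9mm,inner sep=0pt},
 l/.style={rectangle,draw,minimum size=7mm}]
\node[p] (U) at (0,0) {$U$};
\node[p] (V) at (4.4,0) {$V$};
\node[p] (M1) at (2.2,1.3) {$M_1$};
\node[p] (M2) at (2.2,0) {$M_2$};
\node[p] (M3) at (2.2,-1.3) {$M_3$};
\draw (U)--node[above]{$s_1$}(M1)--node[above]{$t_1$}(V);
\draw (U)--node[above]{$s_2$}(M2)--node[above]{$t_2$}(V);
\draw (U)--node[below]{$s_3$}(M3)--node[below]{$t_3$}(V);
\node at (2.2,-2.3) {(a)};
\node[p] (A) at (7,0) {$A$};
\node[p] (B) at (12.6,0) {$B$};
\node[l] (s) at (8.8,1) {$s$};
\node[l] (t) at (8.8,-1) {$t$};
\node[p] (Rs) at (10.8,1) {$R_s$};
\node[p] (Rt) at (10.8,-1) {$R_t$};
\draw[->] (s)--(A); \draw[->] (t)--(A);
\draw[->] (s)--(Rs); \draw[->] (t)--(Rt);
\draw[->] (Rs)--(B); \draw[->] (Rt)--(B);
\node at (9.8,-2.3) {(b)};
\end{tikzpicture}
\caption{\label{fig:structures} (a) The theta network. Each edge is a source. (b) The relay structure. Arrows carry quantum systems, and each circle has a classical input and a classical output.}
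\end{figure}

\section{Exchangeable quantum arrays}

A \emph{network} consists of a finite set $S$ of sources and a finite set of parties. Party $P$ has access to a non-empty set $S_P\subseteq S$, receives an input and returns an output. All alphabets are finite, and the output alphabet may depend on the input. A \emph{correlation} is a conditional distribution $p$ of the outputs given the inputs. A measurement is a finite family of positive operators that sum to the identity.

\begin{defi}[Quantum correlation]\label{def:model}
A correlation is quantum if there are Hilbert spaces $\cH_s$, unit vectors $\Omega_s\in\cH_s$ and measurements $(E^P_{o|x})_o$ on $\bigotimes_{s\in S_P}\cH_s$ such that the operators of different parties commute on $\bigotimes_{s\in S}\cH_s$ and
\[
p(\bm o\mid\bm x)=\Big\langle\Omega,\prod_P E^P_{o_P|x_P}\,\Omega\Big\rangle,\qquad \Omega=\bigotimes_{s\in S}\Omega_s .
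\]
\end{defi}

This definition is permissive, which strengthens the negative results. After purification, it includes tensor-product models of any dimension. It also includes models in which each party's algebra is generated by commuting subalgebras, one per incident source, and the state factorizes over the sources. Indeed, the GNS representation of a product state is a tensor product.

We now describe the copies. Attach a separable unital $C^*$-algebra $\cA_P$ to each party. When a correlation is tested, $\cA_P$ is the universal algebra generated by one projective measurement for each input of $P$. A \emph{site} is a pair $\sigma=(P,\bm i)$ with $\bm i\in\mathbb N^{S_P}$, and its \emph{labels} are the pairs $(s,i_s)$, $s\in S_P$. Let $G$ be the group that applies a separate finitely supported permutation to the indices of each source.

\begin{defi}[Exchangeable quantum array]\label{def:array}
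An exchangeable quantum array consists of unital representations $\pi_{(P,\bm i)}$ of the algebras $\cA_P$ on a common Hilbert space, and a vector state $\omega=\langle\Omega,\cdot\,\Omega\rangle$, such that
\begin{itemize}
\item[a-i)] $\pi_\sigma$ and $\pi_\tau$ commute whenever $\sigma$ and $\tau$ belong to different parties or have no common label;
\item[a-ii)] $\omega\big(\pi_{\sigma_1}(a_1)\cdots\pi_{\sigma_m}(a_m)\big)$ is unchanged when the same $g\in G$ is applied to all the sites.
\end{itemize}
The array is dissociated if $\omega(XY)=\omega(X)\omega(Y)$ for all polynomials $X,Y$ in the entries that involve disjoint sets of labels. It is an inflation of $p$ if it is dissociated and the sites whose indices all equal $1$ reproduce $p$.
\end{defi}

The conditions of \cite{wolfe} at order $n$ are a-i) and a-ii) for indices at most $n$, together with the requirement that disjoint copies of the network yield independent samples from $p$. These conditions are then relaxed to semidefinite programs. Hence a correlation that has an inflation passes every level of the hierarchy.

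Entries of the same party that share a label need not commute, since they may act on a common subsystem. We call an array \emph{fully commuting} if $\pi_\sigma$ and $\pi_\tau$ commute for all $\sigma\ne\tau$. The algebras $\cA_P$ themselves remain arbitrary. The first theorem describes such arrays. It combines the Aldous--Hoover theorem with the quantum de Finetti theorem of \cite{stormer} and \cite{hm}, which is the case of one source and one party.

\begin{thm}[Representation of fully commuting arrays]\label{thm:AH}
Suppose that the sets $S_P$ are distinct. Let $\xi_{\bm j}$, for $\bm j\in\mathbb N^T$ and $T\subseteq S$, be independent uniform variables on $[0,1]$. For every fully commuting exchangeable array there are measurable maps $f_P$, with values in the state space of $\cA_P$, such that
\[
\omega\Big(\prod_{\ell=1}^m\pi_{(P_\ell,\bm i_\ell)}(a_\ell)\Big)
=\mathbb E\prod_{\ell=1}^m f_{P_\ell}\big((\xi_{\bm i_\ell|_T})_{T\subseteq S_{P_\ell}}\big)(a_\ell)
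\]
for all distinct sites $(P_\ell,\bm i_\ell)$ and all $a_\ell\in\cA_{P_\ell}$.
\end{thm}

Parties with the same set of sources can be merged before the theorem is applied. The proofs of this and all later results are collected in the Appendix.

\begin{cor}[Classical sources with quantum outputs]\label{cor:classical}
If the array in Theorem~\ref{thm:AH} is also dissociated, there are measurable state-valued maps $h_P$ such that
\[
\omega\Big(\prod_P\pi_{(P,\bm 1)}(a_P)\Big)=\int_{[0,1]^S}\prod_P h_P\big((u_s)_{s\in S_P}\big)(a_P)\,\mathrm du .
\]
\end{cor}

Thus independent sources can be recovered from a fully commuting inflation, as in the classical result of \cite{nw}. The next section shows that this is no longer true under a-i) alone.

\section{A network for which inflation is incomplete}

The \emph{theta network} has parties $U,V,M_1,M_2,M_3$. For $a=1,2,3$, a source $s_a$ joins $U$ to $M_a$ and a source $t_a$ joins $V$ to $M_a$. Party $U$ has input $x\in\{1,2,3\}$, party $V$ has input $y\in\{1,\ldots,5\}$, and the other parties have no input. The outputs $u,v,m_1,m_2,m_3$ take values in $\{\pm1\}$. Put
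\begin{align*}
e_{xy}&=\mathbb E_p\Big[uv\prod_{b\ne x}m_b\,\Big|\,x,y\Big],\\
\cS(p)&=e_{11}+e_{22}+e_{33}+\frac{e_{14}+e_{24}+e_{15}-e_{25}}{\sqrt2}.
\end{align*}
Let $n_1,n_2,n_3$ be the standard basis of $\mathbb R^3$, and let $n_4=(n_1+n_2)/\sqrt2$ and $n_5=(n_1-n_2)/\sqrt2$. Define
\begin{equation}\label{eq:pstar}
p^\star(u,v,m_1,m_2,m_3\mid x,y)=\frac1{32}\Big(1+\langle n_x,n_y\rangle\,uv\prod_{b\ne x}m_b\Big).
\end{equation}
For this correlation $e_{xy}=\langle n_x,n_y\rangle$, so $\cS(p^\star)=5$.

\begin{prp}[Existence of an inflation]\label{prop:inflation}
The correlation $p^\star$ has an inflation.
\end{prp}

\begin{thm}[Incompleteness of quantum inflation]\label{thm:theta}
Every quantum correlation in the theta network satisfies
\[
\cS(p)\le 5-\frac1{1225}.
\]
Consequently, $p^\star$ passes every level of quantum inflation and lies outside the closed convex hull of the quantum correlations.
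\end{thm}

The inflation in Proposition~\ref{prop:inflation} is built from fermionic modes. To prove the bound, we take two copies of each source. A value of $\cS$ close to $5$ forces the exchange of the two copies of $s_2$ to nearly reverse the sign of a vector of the form $\zeta\otimes\zeta$. In a tensor product of Hilbert spaces, however, the expectation of this exchange is the purity of a reduced state \citep{ekert}, and so it is non-negative.

Several ingredients come from earlier work. The detection of fermionic statistics by three hopping operators is due to \cite{lw}, and \cite{guaita} showed that overlapping cycles obstruct local encodings of fermions into qubits. An advantage of fermions in network experiments has been announced by \cite{mk}. We have not been able to compare their construction with ours, and we claim no priority for the existence of such an advantage. The last term of $\cS$ is the expression of \cite{chsh}, used across an entanglement swap as in \cite{renou}.

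The failure does not depend on the presence of inputs, and it occurs in many networks. We regard a simple graph as a network whose vertices are parties and whose edges are sources.

\begin{cor}[Further incomplete networks]\label{cor:more}
Quantum inflation is incomplete
\begin{itemize}
\item[n-i)] for a network with seven parties, eight bipartite sources and no inputs;
\item[n-ii)] for every graph with an induced subgraph consisting of two non-adjacent vertices joined by three internally disjoint paths.
\end{itemize}
\end{cor}

\section{A causal structure with no complete hierarchy}

The correlation $p^\star$ can be excluded by adding the purity constraint to the hierarchy. One may then hope that enough additional constraints would always restore completeness. We now show that this is impossible for general causal structures, in which a node may pass a quantum system to another node.

The \emph{relay structure} has two independent sources $s$ and $t$. Each sends one share to a party $A$ and the other share to its own relay, $R_s$ or $R_t$. A relay receives a classical input, returns a classical output and sends a quantum system to a party $B$. Both parties have classical inputs and outputs.

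\begin{defi}[Commuting-operator relay model]\label{def:relay}
For $r\in\{s,t\}$, let $\Omega_r\in\cH_r$ be a unit vector, $\cM_r$ a von Neumann algebra on $\cH_r$, and $\mathcal N_r$ another von Neumann algebra. Let $\Lambda^r_{c|z}:\mathcal N_r\to\cM_r'$ be normal completely positive maps with $\sum_c\Lambda^r_{c|z}(1)=1$. Given measurements $A_{a|x}\in\cM_s\bar\otimes\cM_t$ and $N_{b|y}\in\mathcal N_s\bar\otimes\mathcal N_t$, set
\[
p(a,b,c,c'\mid x,y,z,z')=\big\langle\Omega,\,A_{a|x}\,(\Lambda^s_{c|z}\otimes\Lambda^t_{c'|z'})(N_{b|y})\,\Omega\big\rangle,
\qquad\Omega=\Omega_s\otimes\Omega_t .
\]
We write $\cQ_{\rm com}$ for the set of these correlations, and $\cQ_{\rm fin}$ for the subset realized with finite-dimensional quantum systems.
\end{defi}

\begin{defi}[Outer hierarchy]
An outer hierarchy is an algorithm that receives the alphabets and a level $k$, and returns a first-order formula over the real field, with rational coefficients, defining a closed set $\mathcal O_k$ of correlations.
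\end{defi}

The definition covers computable sequences of semidefinite programs with bounded variables and polynomial dependence on $p$. In particular, it covers quantum inflation and its refinements.

\begin{thm}[Non-existence of a complete hierarchy]\label{thm:nogo}
For the relay structure, no outer hierarchy satisfies
\[
\cQ_{\rm fin}\subseteq\bigcap_{k\ge1}\mathcal O_k\subseteq\overline{\cQ_{\rm com}}
\]
for all choices of the alphabets.
\end{thm}

The proof is a reduction from the theorem of \cite{ji}. That theorem concerns tensor-product strategies, so the task is to force a tensor product inside a commuting-operator model. When both relays forward their shares, $B$ certifies that one observable of $A$ exchanges two copies of a strategy for a nonlocal game. When a relay measures its share instead, it certifies that the corresponding copy is located in its own source. The exchange then produces a state in which the game is won across $\cH_s\otimes\cH_t$.

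The relays act like the switches of routed Bell tests \citep{cvp,lpp}. The use of the exchange is modelled on the link between approximately inner flips and amenability in \cite{connes}. Linear relations among projections are imposed through synchronous correlations, as in \cite{dpp}.

\section{Conclusions and future directions}

Separate exchangeability characterizes independent classical sources, and Theorem~\ref{thm:AH} shows that it still does so when the parties output quantum states. It does not characterize independent quantum sources. The completeness theorem for trees therefore cannot be extended to all networks, and for general causal structures no computable refinement of inflation can be complete.

Two questions are not decided here. The proof of Theorem~\ref{thm:nogo} needs relays, so it does not exclude a complete hierarchy, different from inflation, for all networks in the sense of Section~2. Moreover, we have not optimized the constant in Theorem~\ref{thm:theta}, and we do not know the exact quantum value of $\cS$.

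\newpage
\section*{A - Appendix}
\renewcommand{\thesection}{A\arabic{section}}
\setcounter{section}{0}

\section{Proof of Theorem~\ref{thm:AH} and Corollary~\ref{cor:classical}}

Let $I$ be the set of sites. For $R\subseteq I$, let $\cM_R$ be the von Neumann algebra generated by the entries in $R$. We may assume that $\Omega$ is cyclic for $\cM_I$. By a-ii), there are unitaries $W_g$ with $W_g\Omega=\Omega$ and $W_g\pi_\sigma(a)W_g^*=\pi_{g\sigma}(a)$. The tail algebra
\[
\cZ=\bigcap_{F\text{ finite}}\cM_{I\setminus F}
\]
commutes with every entry. Hence it is central in $\cM_I$, and $\omega$ is faithful on it. Let $R(\sigma)$ be the set of sites having a label that $\sigma$ does not have. Its complement is finite, so $\cZ\subseteq\cM_{R(\sigma)}$. We need the following lemma.

\begin{lem}\label{lem:tail}
For each site $\sigma$ there is a unique positive unital linear map $E_\sigma:\cA_P\to\cZ$, where $P$ is the party of $\sigma$, such that
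\[
\omega(\pi_\sigma(a)Y)=\omega(E_\sigma(a)Y)\qquad\text{for all }a\in\cA_P,\ Y\in\cM_{R(\sigma)}.
\]
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
Take $0\le a\le1$ and put $A=\pi_\sigma(a)$. Let $d$ be the infimum of $\|(A-Y)\Omega\|$ over self-adjoint $Y\in\cM_{R(\sigma)}$. By Kaplansky's density theorem, $d$ is approached by self-adjoint $Y_n\in\cM_{T_n}$, with $T_n\subset R(\sigma)$ finite. Since $A$ and $Y_n$ commute, truncating the spectrum of $Y_n$ to $[0,1]$ does not increase the error. We may thus assume $0\le Y_n\le1$.

Choose $g_n\in G$ that fixes the labels of $\sigma$ and sends every other label occurring in $T_n$ to a label with index larger than $n$. Then $Y_n'=W_{g_n}Y_nW_{g_n}^*$ has the same error as $Y_n$, and every site of $g_nT_n$ has an index larger than $n$. A weak cluster point $Z$ of $(Y_n')$ therefore lies in $\cZ$ and satisfies $0\le Z\le1$ and $\|(A-Z)\Omega\|\le d$.

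Thus $Z$ is a minimizer, and $\operatorname{Re}\omega((A-Z)Y)=0$ for all self-adjoint $Y\in\cM_{R(\sigma)}$. The operators $A-Z$ and $Y$ commute, so this expectation is real and vanishes. The required identity follows by linearity. Faithfulness of $\omega$ on $\cZ$ gives uniqueness, and hence $a\mapsto Z$ extends to a positive unital linear map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:AH}]
Order the distinct sites $\sigma_1,\ldots,\sigma_m$ by non-decreasing number of labels. As the sets $S_P$ are distinct, a site is determined by its labels, and so $\sigma_j\in R(\sigma_\ell)$ for $j>\ell$. Applying Lemma~\ref{lem:tail} successively for $\ell=1,\ldots,m$ gives
\begin{equation}\label{eq:fact}
\omega\Big(\prod_\ell\pi_{\sigma_\ell}(a_\ell)\Big)=\omega\Big(\prod_\ell E_{\sigma_\ell}(a_\ell)\Big).
\end{equation}
Identify $(\cZ,\omega)$ with the bounded random variables on a probability space. Each $E_\sigma$ is a unital contraction. Choosing versions on a countable dense $\mathbb Q[\ii]$-subspace containing $1$, we obtain a random state $\rho_\sigma$ with $\rho_\sigma(a)=E_\sigma(a)$ almost surely. Uniqueness in Lemma~\ref{lem:tail} gives $W_gE_\sigma(a)W_g^*=E_{g\sigma}(a)$. All joint moments of $(\rho_\sigma)$, and hence its law, are therefore $G$-invariant.

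The vectors $(\rho_{(P,\bm i|_{S_P})})_P$, $\bm i\in\mathbb N^S$, thus form a separately exchangeable array in a compact metrizable space. By the Aldous--Hoover theorem \citep[Chapter~7]{kallenberg}, any such array has the law of $f((\xi_{\bm i|_T})_{T\subseteq S})$, $\bm i\in\mathbb N^S$, for a measurable $f$. Take $\bm i$ and $\bm i'$ that agree exactly on $S_P$. The $P$-components at $\bm i$ and $\bm i'$ are almost surely equal, and they are conditionally independent given $(\xi_{\bm i|_T})_{T\subseteq S_P}$. Hence they are almost surely a function $f_P$ of these variables. Together with \eqref{eq:fact}, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classical}]
Fix self-adjoint elements $a_P$. Let $\phi(\xi_\emptyset)$ be the conditional expectation of $\prod_Pf_P((\xi_{\bm1|_T})_{T\subseteq S_P})(a_P)$ given $\xi_\emptyset$. Dissociation, applied to two disjoint copies of the network, gives $\mathbb E\phi^2=(\mathbb E\phi)^2$. Hence $\phi$ is almost surely constant. By separability, one fixed value of $\xi_\emptyset$ reproduces these constants for all $(a_P)$. Now assign each non-empty $T$ to a source $s(T)\in T$, and encode the variables $\xi_{\bm1|_T}$ with $s(T)=s$ in a single uniform variable $u_s$. If $T\subseteq S_P$, then $s(T)\in S_P$, which gives the stated form.
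\end{proof}

\section{Proof of Proposition~\ref{prop:inflation}}

\begin{proof}[Proof of Proposition~\ref{prop:inflation}]
Take the fermionic Fock space with one mode for each label, and let $\Omega$ be the vacuum. A mode with annihilation operator $c$ gives the two self-adjoint unitaries $c+c^*$ and $\ii(c-c^*)$. Denote them by $\gamma_{a,i},\gamma'_{a,i}$ for the label $(s_a,i)$, and by $\eta_{a,j},\eta'_{a,j}$ for the label $(t_a,j)$. Any two distinct generators anticommute, and
\[
\gamma_{a,i}\gamma'_{a,i}\Omega=\eta_{a,j}\eta'_{a,j}\Omega=-\ii\Omega .
\]
For each cyclic ordering $(a,b,c)$ of $(1,2,3)$, define the observables of $U$, $V$ and $M_a$ by
\[
A_a^{\bm i}=\ii\gamma_{b,i_b}\gamma_{c,i_c},\qquad
B_a^{\bm j}=-\ii\eta_{b,j_b}\eta_{c,j_c},\qquad
C_a^{ij}=\ii\gamma'_{a,i}\eta'_{a,j}.
\]
Set $B_4^{\bm j}=(B_1^{\bm j}+B_2^{\bm j})/\sqrt2$ and $B_5^{\bm j}=(B_1^{\bm j}-B_2^{\bm j})/\sqrt2$. Since $B_1^{\bm j}$ and $B_2^{\bm j}$ anticommute, all these operators are self-adjoint unitaries, and so they define projective measurements.

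Even polynomials in disjoint sets of generators commute, which gives a-i). A permutation of the modes is implemented by a unitary fixing the vacuum, which gives a-ii). The vacuum state factorizes on even polynomials in disjoint sets of modes, so the array is dissociated.

It remains to compute the correlation of one copy, and we drop the indices. We have
\[
A_aC_bC_cB_a=-\gamma_b\gamma_c\gamma_b'\eta_b'\gamma_c'\eta_c'\eta_b\eta_c
=(\gamma_b\gamma_b')(\gamma_c\gamma_c')(\eta_b\eta_b')(\eta_c\eta_c'),
\]
because the reordering has five inversions. This operator fixes $\Omega$. A monomial in distinct generators has zero vacuum expectation unless it contains both generators or neither generator of every mode. Consider the products of at most one $A_a$, at most one of $B_1,B_2,B_3$, and a subset of the $C$'s. Only the identity and the three products above meet this condition. By linearity in $B_y$, all moments of the outputs agree with \eqref{eq:pstar}.
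\end{proof}

\section{Proof of Theorem~\ref{thm:theta}}

Fix a quantum model, and let $A_x$, $B_y$ and $C_a$ be the differences of the two measurement operators of $U$, $V$ and $M_a$. A self-adjoint contraction $O$ equals $\frac12\int_{-1}^1\operatorname{sgn}(O-r)\,\mathrm dr$, where $\operatorname{sgn}0=1$. The integrand lies in the von Neumann algebra generated by $O$, and $\cS$ is affine in each observable. We may therefore assume that all the observables are self-adjoint unitaries. Write $D_a=\prod_{b\ne a}C_b$. We begin with the relations forced by a large value of $\cS$.

\begin{lem}\label{lem:rel}
We have $\cS\le5$. With $\delta=\sqrt{2(5-\cS)}$,
\begin{align}
\|(A_a-D_aB_a)\Omega\|&\le\delta,\qquad a=1,2,3,\label{eq:r1}\\
\|(A_3-B_3B_2B_1A_2A_1)\Omega\|&\le3\delta,\label{eq:r2}\\
\|(A_1A_2+A_2A_1)\Omega\|&\le5\delta.\label{eq:r3}
\end{align}
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:rel}]
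Put $G_\pm=(A_1D_1\pm A_2D_2)/\sqrt2$. Since $G_+^2+G_-^2=2$, expanding the squares gives
\[
2(5-\cS)=\sum_{a=1}^3\|(A_a-D_aB_a)\Omega\|^2+\|(G_+-B_4)\Omega\|^2+\|(G_--B_5)\Omega\|^2 .
\]
This proves $\cS\le5$ and \eqref{eq:r1}. The unitaries $D_aB_a$ commute with all the $A_x$, and $D_1D_2D_3=1$. Three applications of \eqref{eq:r1} thus give $\|(A_1A_2A_3-B_3B_2B_1)\Omega\|\le3\delta$, and multiplication by $A_2A_1$ yields \eqref{eq:r2}. Finally,
\[
\tfrac12D_1D_2(A_1A_2+A_2A_1)=G_+^2-1=(G_++B_4)(G_+-B_4),
\]
so the left side of \eqref{eq:r3} is at most $2(\sqrt2+1)\delta\le5\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:theta}]
Replace each $\cH_s$ by $\cH_s\otimes\cH_s$, and let $\Psi=\Omega\otimes\Omega$. For $\bm i=i_1i_2i_3\in\{1,2\}^3$, let $A_a^{\bm i}$ be $A_a$ acting on copy $i_b$ of $s_b$, for $b=1,2,3$. Define $B_y^{\bm j}$ and $C_a^{ij}$ in the same way. Operators with disjoint labels commute. Operators of different parties also commute. Indeed, two parties share at most one source, so the operators either have disjoint labels or belong to a common copy of the network. Lemma~\ref{lem:rel} holds on $\Psi$ in each copy of the network.

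Define the unitaries
\[
K=B_3^{111}B_2^{111}B_1^{111},\qquad
\widehat A_a^{\bm i}=B_a^{222}\prod_{b\ne a}C_b^{i_b2}.
\]
We call $\widehat A_a^{\bm i}$ the mirror of $A_a^{\bm i}$. It does not depend on $i_a$, and it commutes with $K$ and with every observable of $U$. Write $\Phi\approx_k\Phi'$ if $\|\Phi-\Phi'\|\le k\delta$. By \eqref{eq:r1}, $A_a^{\bm i}\Psi\approx_1\widehat A_a^{\bm i}\Psi$. This has two consequences.
\begin{itemize}
\item[m-i)] For observables $w_1,\ldots,w_\ell$ of $U$, we have $w_1\cdots w_\ell\Psi\approx_\ell\widehat w_\ell\cdots\widehat w_1\Psi$. Hence two words of length $\ell$ with the same sequence of mirrors agree on $\Psi$ up to $2\ell\delta$.
\item[m-ii)] If $R$ is a polynomial in $K$ and the observables of $U$, with $\|R\|\le2$, and $w$ is an observable of $U$, then $\|Rw\Psi\|\le\|R\widehat w\Psi\|+2\delta=\|R\Psi\|+2\delta$.
\end{itemize}

Write $X,Y,Z$ for $A_1,A_2,A_3$, so that \eqref{eq:r2} reads $Z^{\bm i}\Psi\approx_3KY^{\bm i}X^{\bm i}\Psi$. We compare the unit vectors
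\[
\Phi_1=Z^{111}Z^{222}\Psi,\qquad\Phi_2=Z^{121}Z^{212}\Psi .
\]
For the first,
\begin{align*}
\Phi_1&\approx_3 KZ^{111}Y^{222}X^{222}\Psi &&\text{by \eqref{eq:r2}}\\
&= KY^{222}X^{222}Z^{111}\Psi &&\text{by disjointness of labels}\\
&\approx_2 KY^{222}X^{222}Z^{112}\Psi &&\text{by m-i)}\\
&\approx_3 K^2Y^{222}X^{222}Y^{112}X^{112}\Psi &&\text{by \eqref{eq:r2}}\\
&\approx_8 K^2Y^{212}X^{122}Y^{122}X^{212}\Psi &&\text{by m-i)}.
\end{align*}
For the second,
\begin{align*}
\Phi_2&\approx_3 KZ^{121}Y^{212}X^{212}\Psi &&\text{by \eqref{eq:r2}}\\
&= KY^{212}Z^{121}X^{212}\Psi &&\text{by disjointness of labels}\\
&\approx_4 KY^{212}Z^{122}X^{212}\Psi &&\text{by m-i) and m-ii)}\\
&\approx_5 K^2Y^{212}Y^{122}X^{122}X^{212}\Psi &&\text{by \eqref{eq:r2} and m-ii)}\\
&\approx_7 -K^2Y^{212}X^{122}Y^{122}X^{212}\Psi &&\text{by \eqref{eq:r3} and m-ii)}.
\end{align*}
Adding the errors gives $\|\Phi_1+\Phi_2\|\le35\delta$.

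On the other hand, $\Phi_1=\zeta\otimes\zeta$ with $\zeta=A_3\Omega$, and $\Phi_2$ is obtained from $\Phi_1$ by exchanging the two copies of $\cH_{s_2}$. Let $(\lambda_k)$ be the Schmidt coefficients of $\zeta$ between $\cH_{s_2}$ and the remaining sources. Then $\langle\Phi_1,\Phi_2\rangle=\sum_k\lambda_k^4\ge0$. Therefore
\[
2\le\|\Phi_1+\Phi_2\|^2\le35^2\cdot2(5-\cS),
\]
which is the stated bound. The last assertion follows from Proposition~\ref{prop:inflation}, since $\cS$ is linear and continuous.
\end{proof}

\section{Proof of Corollary~\ref{cor:more}}

\begin{proof}[Proof of Corollary~\ref{cor:more}]
A source available to only one party can be removed from a quantum model. To do so, replace that party's operators $E$ by $(\mathrm{id}\otimes\phi)(E)$, where $\phi$ is the state of the source. This preserves positivity, normalization, commutation with the other parties, and the correlation.

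For n-i), we follow \cite{fritz}. Attach a new party to $U$ and another to $V$, each through a new source. The new parties output $x$ and $y$, and the target distribution is $p^\star(\cdot\mid x,y)/15$. To inflate it, take independent uniform classical variables for the copies of the new sources, and let them select the observables of Proposition~\ref{prop:inflation}. Conversely, take a quantum model in which every $(x,y)$ has positive probability. Conditioning on $x$ and $y$ leaves the two new sources in states $\phi_x$ and $\phi'_y$. Removing them as above gives a quantum model of the theta network for the conditional distribution. Thus Theorem~\ref{thm:theta} applies, and the target is not a limit of quantum correlations.

For n-ii), call the two vertices $U$ and $V$, and let $m_a$ be the product of the outputs of the inner vertices of path $a$. Given a quantum model, discard the parties outside the subgraph and merge the inner vertices of each path. Since the subgraph is induced, every source other than the six end edges is now available to at most one party. Removing these sources shows that $\cS\le5-1/1225$.

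To obtain an inflation with $\cS=5$, let the outside parties return constants. Attach a fermionic mode to each copy of each path edge, and give one of its two generators to each endpoint. Let $U$ and $V$ act as in Proposition~\ref{prop:inflation}, and let each inner vertex measure $\ii$ times the product of its two generators. In the product along path $a$, each inner edge contributes both of its generators, whose product acts on the vacuum as $\pm\ii$. In the expectations $e_{xy}$, the path may therefore be replaced by $\pm\ii\gamma_a'\eta_a'$. The sign is corrected by relabelling one output.
\end{proof}

\section{Proof of Theorem~\ref{thm:nogo}}

We use the main theorem of \cite{ji} in its synchronous form \citep[see also][]{mny}. There is an algorithm that assigns to each Turing machine a finite question set $\mathcal X$, a finite answer set, and a set $L$ of losing quadruples $(q,r,a,b)$, with the following properties.
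\begin{itemize}
\item[g-i)] If the machine halts, there are projective measurements $(\Pi_{a|q})_a$, $q\in\mathcal X$, on some $\mathbb C^d$ with $\tr(\Pi_{a|q}\Pi_{b|r})=0$ for all $(q,r,a,b)\in L$.
\item[g-ii)] If it does not halt, then $\sum_{L}\langle\psi,(E_{a|q}\otimes E'_{b|r})\psi\rangle\ge1/2$ for all measurements $E,E'$ on two Hilbert spaces and every unit vector $\psi$ in their tensor product.
\end{itemize}
In g-ii), the infinite-dimensional case follows from the finite-dimensional one by approximating $\psi$ and compressing the measurements.

We construct alphabets and a rational polytope $\mathcal K$ of correlations from this game. Each relay has inputs $\mathcal X\cup\{*\}$. It returns an answer on an input in $\mathcal X$ and a constant on $*$. The parties $A$ and $B$ have the same inputs:
\begin{itemize}
\item the inputs $(s,q)$ and $(t,q)$, for $q\in\mathcal X$, whose outputs are answers;
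\item an input $0$, with output $f\in\{\pm1\}$;
\item for each question--answer pair $k=(q,a)$, an input $(k,+)$ with output $(f,u)\in\{\pm1\}\times\{0,1,2\}$, and an input $(k,-)$ with output $h\in\{\pm3,\pm5\}$.
\end{itemize}
Introduce a formal variable $\theta_{o|x}$ for each input $x$ and output $o$. Put $F=\sum_ff\theta_{f|0}$ and, for $k=(q,a)$, put $P_k=\theta_{a|(s,q)}$ and $Q_k=\theta_{a|(t,q)}$. Define the linear forms
\begin{align*}
\ell_{k1}&=\sum_{f,u}f\,\theta_{(f,u)|(k,+)}-F,\\
\ell_{k2}&=\sum_{f,u}u\,\theta_{(f,u)|(k,+)}-P_k-Q_k,\\
\ell_{k3}&=\sum_hh\,\theta_{h|(k,-)}-3F-4(P_k-Q_k),\\
\ell_{k4}&=\sum_h(h^2-9)\,\theta_{h|(k,-)}-16\sum_{f,u}(2u-u^2)\,\theta_{(f,u)|(k,+)}.
\end{align*}
Their purpose is explained by the next lemma.

\begin{lem}\label{lem:flip}
Suppose that, in a unital complex algebra, the elements $(\theta_{o|x})_o$ are orthogonal idempotents summing to $1$ for each $x$, and that all the forms $\ell_{kj}$ vanish. Then $F^2=1$ and $P_kF=FQ_k$ for every $k$.
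\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:flip}]
The first claim is immediate. Drop the index $k$. By $\ell_1=\ell_2=0$, the elements $F$ and $P+Q$ commute. Since $(P-Q)^2=2(P+Q)-(P+Q)^2$, the relations $\ell_2=\ell_3=\ell_4=0$ give
\[
\big(3F+4(P-Q)\big)^2=9+16(P-Q)^2 .
\]
Hence $(P-Q)F=F(Q-P)$. Adding $(P+Q)F=F(P+Q)$ gives the result.
\end{proof}

Write $p_*(o,o'\mid x,x')$ for the marginal of $A$ and $B$ when both relays have input $*$. The polytope $\mathcal K$ is defined by the following conditions.
\begin{itemize}
\item[k-i)] $p_*(o,o'\mid x,x)=0$ whenever $o\ne o'$.
\item[k-ii)] $\sum\lambda_{o|x}\lambda_{o'|x'}\,p_*(o,o'\mid x,x')=0$ for each of the forms $\ell_{kj}=\sum\lambda_{o|x}\theta_{o|x}$.
\item[k-iii)] If $A$ has input $(s,q)$ and $R_s$ has input $q$, their outputs agree with probability one. The same holds with $t$ in place of $s$.
\item[k-iv)] $p_*(a,b\mid(t,q),(t,r))=0$ for all $(q,r,a,b)\in L$.
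\end{itemize}

\begin{lem}\label{lem:reduction}
If the machine halts, then $\mathcal K\cap\cQ_{\rm fin}\ne\emptyset$. If it does not halt, then $\mathcal K\cap\overline{\cQ_{\rm com}}=\emptyset$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
Suppose first that the machine halts, and let each source emit a maximally entangled state of local dimension $d$. For party $A$, take $P_k=\Pi_{a|q}\otimes1$ and $Q_k=1\otimes\Pi_{a|q}$, and let $F$ exchange the two factors of $\mathbb C^d\otimes\mathbb C^d$. Then $F$ commutes with $P_k+Q_k$ and anticommutes with $P_k-Q_k$. On input $(k,+)$, party $A$ measures $F$ and $P_k+Q_k$ jointly. On input $(k,-)$, it measures $3F+4(P_k-Q_k)$. The square of this operator is $9+16(P_k-Q_k)^2$, so its spectrum lies in $\{\pm3,\pm5\}$. All the forms $\ell_{kj}$ vanish.

A relay forwards its share on input $*$, and measures $(\Pi_{a|q}^{\mathsf T})_a$ on input $q$. Party $B$ uses the transposes of the projections $A_{o|x}$ of $A$. Then k-iii) holds, and
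\[
p_*(o,o'\mid x,x')=d^{-2}\tr(A_{o|x}A_{o'|x'}),
\]
which gives the other three conditions.

For the second claim, suppose that a sequence of commuting-operator models has correlations converging to a point of $\mathcal K$. We show that g-ii) fails. We suppress the index of the sequence, and write $\Phi\simeq\Phi'$ if $\|\Phi-\Phi'\|\to0$. Let $\cM=\cM_s\bar\otimes\cM_t$. The relevant marginals are given by the measurements $A_{o|x}\in\cM$ and
\[
B_{o|x}=(\Lambda^s_{*}\otimes\Lambda^t_{*})(N_{o|x})\in\cM',\qquad
C_{a|q}=\Lambda^s_{a|q}(1)\in\cM_s',\qquad
D_{a|q}=\Lambda^t_{a|q}(1)\in\cM_t',
\]
where $\Lambda^s_*$ and $\Lambda^t_*$ are the maps for the input $*$. By k-i),
\[
\sum_o\|(A_{o|x}-B_{o|x})\Omega\|^2\le2-2\sum_o\langle\Omega,A_{o|x}B_{o|x}\Omega\rangle\longrightarrow0 .
\]
The same estimate applies to k-iii). Substituting $A_{o|x}$ for $\theta_{o|x}$ in $F$, $P_k$ and $Q_k$, we obtain
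\begin{equation}\label{eq:sync}
A_{o|x}\Omega\simeq B_{o|x}\Omega,\qquad
P_{(q,a)}\Omega\simeq C_{a|q}\Omega,\qquad
Q_{(q,a)}\Omega\simeq D_{a|q}\Omega .
\end{equation}

Let $\mathcal I$ be the set of bounded sequences $T\in\cM$ with $T\Omega\simeq0$. It is a left ideal. It is also stable under right multiplication by each $A_{o|x}$, because
\[
TA_{o|x}\Omega\simeq TB_{o|x}\Omega=B_{o|x}T\Omega .
\]
Moreover, $A_{o|x}B_{o'|x'}$ is a positive contraction, so \eqref{eq:sync} shows that
\begin{equation}\label{eq:zero}
A_{o|x}A_{o'|x'}\in\mathcal I\qquad\text{whenever }p_*(o,o'\mid x,x')\to0 .
\end{equation}
For each form $\ell=\ell_{kj}$, condition k-ii) says that $\langle\ell(A)\Omega,\ell(B)\Omega\rangle\to0$. By \eqref{eq:sync}, this gives $\ell(A)\in\mathcal I$. Lemma~\ref{lem:flip} thus applies to the algebra generated by the sequences $A_{o|x}$, modulo its intersection with $\mathcal I$. We conclude that $F^2-1$ and $P_kF-FQ_k$ belong to $\mathcal I$. In particular, $\psi=F\Omega$ satisfies $\|\psi\|\to1$.

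Let $\omega_t$ be the vector state of $\Omega_t$, and define measurements on $\cH_s$ by
\[
E_{a|q}=(\mathrm{id}\otimes\omega_t)(P_{(q,a)})\in\cM_s .
\]
The vector $E_{a|q}\Omega$ is the orthogonal projection of $P_{(q,a)}\Omega$ onto $\cH_s\otimes\Omega_t$. This subspace contains $C_{a|q}\Omega$, so \eqref{eq:sync} gives $E_{a|q}-P_{(q,a)}\in\mathcal I$. For $(q,r,a,b)\in L$, we now have
\begin{align*}
(E_{a|q}\otimes D_{b|r})\psi
&=E_{a|q}FD_{b|r}\Omega
\simeq E_{a|q}FQ_{(r,b)}\Omega\\
&\simeq P_{(q,a)}FQ_{(r,b)}\Omega
\simeq FQ_{(q,a)}Q_{(r,b)}\Omega\simeq0 .
\end{align*}
The last step uses k-iv) and \eqref{eq:zero}. The measurements $E$ and $D$ act on $\cH_s$ and $\cH_t$, respectively. With the vectors $\psi/\|\psi\|$, they make the sum in g-ii) tend to zero. Hence the machine halts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nogo}]
Suppose that such an outer hierarchy exists. Given a Turing machine, compute $\mathcal K$ and test, for $k=1,2,\ldots$, whether
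\[
\mathcal K\cap\mathcal O_1\cap\cdots\cap\mathcal O_k=\emptyset .
\]
Each test is effective, since the first-order theory of the real field is decidable. If the machine halts, Lemma~\ref{lem:reduction} shows that all these sets are non-empty. If it does not halt, their intersection is empty. They are compact and decreasing, so one of them is then empty. The non-halting machines would therefore be recursively enumerable, which is false.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem[Aldous(1981)]{aldous}
Aldous, D. J. (1981), `Representations for partially exchangeable arrays of random variables', \emph{J. Multivariate Anal.} \textbf{11}, 581--598.

\bibitem[Chaturvedi et~al.(2024)]{cvp}
Chaturvedi, A., Viola, G. \& Paw{\l}owski, M. (2024), `Extending loophole-free nonlocal correlations to arbitrarily large distances', \emph{npj Quantum Inf.} \textbf{10}.

\bibitem[Clauser et~al.(1969)]{chsh}
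Clauser, J. F., Horne, M. A., Shimony, A. \& Holt, R. A. (1969), `Proposed experiment to test local hidden-variable theories', \emph{Phys. Rev. Lett.} \textbf{23}, 880--884.

\bibitem[Connes(1976)]{connes}
Connes, A. (1976), `Classification of injective factors', \emph{Ann. of Math.} \textbf{104}, 73--115.

\bibitem[Dykema et~al.(2019)]{dpp}
Dykema, K., Paulsen, V. I. \& Prakash, J. (2019), `Non-closure of the set of quantum correlations via graphs', \emph{Comm. Math. Phys.} \textbf{365}, 1125--1142.

\bibitem[Ekert et~al.(2002)]{ekert}
Ekert, A. K. et al. (2002), `Direct estimations of linear and nonlinear functionals of a quantum state', \emph{Phys. Rev. Lett.} \textbf{88}, 217901.

\bibitem[Fritz(2012)]{fritz}
Fritz, T. (2012), `Beyond Bell's theorem: correlation scenarios', \emph{New J. Phys.} \textbf{14}, 103001.

\bibitem[Guaita(2025)]{guaita}
Guaita, T. (2025), `On the locality of qubit encodings of local fermionic modes', \emph{Quantum} \textbf{9}.

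\bibitem[Hoover(1979)]{hoover}
Hoover, D. N. (1979), `Relations on probability spaces and arrays of random variables', preprint, Institute for Advanced Study.

\bibitem[Hudson \& Moody(1976)]{hm}
Hudson, R. L. \& Moody, G. R. (1976), `Locally normal symmetric states and an analogue of de Finetti's theorem', \emph{Z. Wahrsch. Verw. Gebiete} \textbf{33}, 343--351.

\bibitem[Ji et~al.(2020)]{ji}
Ji, Z., Natarajan, A., Vidick, T., Wright, J. \& Yuen, H. (2020), `$\mathrm{MIP}^*=\mathrm{RE}$', arXiv:2001.04383.

\bibitem[Kallenberg(2005)]{kallenberg}
Kallenberg, O. (2005), \emph{Probabilistic Symmetries and Invariance Principles}, Springer.

\bibitem[Levin \& Wen(2003)]{lw}
Levin, M. \& Wen, X.-G. (2003), `Fermions, strings, and gauge fields in lattice spin models', \emph{Phys. Rev. B} \textbf{67}, 245316.

\bibitem[Ligthart et~al.(2023)]{lgg}
Ligthart, L. T., Gachechiladze, M. \& Gross, D. (2023), `A convergent inflation hierarchy for quantum causal structures', \emph{Comm. Math. Phys.} \textbf{401}; arXiv:2110.14659.

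\bibitem[Ligthart \& Gross(2023)]{lg}
Ligthart, L. T. \& Gross, D. (2023), `The inflation hierarchy and the polarization hierarchy are complete for the quantum bilocal scenario', \emph{J. Math. Phys.} \textbf{64}; arXiv:2212.11299.

\bibitem[Lobo et~al.(2024)]{lpp}
Lobo, E. P., Pauwels, J. \& Pironio, S. (2024), `Certifying long-range quantum correlations through routed Bell tests', \emph{Quantum} \textbf{8}, 1332.

\bibitem[Moradi Kalarde et~al.(2026)]{mk}
Moradi Kalarde, F. et al. (2026), `Fermions are fundamentally more nonlocal than bosons', preprint (bibliographic details not verified).

\bibitem[Mousavi et~al.(2022)]{mny}
Mousavi, H., Nezhadi, S. S. \& Yuen, H. (2022), `Nonlocal games, compression theorems, and the arithmetical hierarchy', \emph{Proc. 54th ACM Symposium on Theory of Computing}.

\bibitem[Navascu\'es et~al.(2008)]{npa}
Navascu\'es, M., Pironio, S. \& Ac\'in, A. (2008), `A convergent hierarchy of semidefinite programs characterizing the set of quantum correlations', \emph{New J. Phys.} \textbf{10}, 073013.

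\bibitem[Navascu\'es \& Wolfe(2020)]{nw}
Navascu\'es, M. \& Wolfe, E. (2020), `The inflation technique completely solves the causal compatibility problem', \emph{J. Causal Inference} \textbf{8}, 70--91.

\bibitem[Renou et~al.(2021)]{renou}
Renou, M.-O. et al. (2021), `Quantum theory based on real numbers can be experimentally falsified', \emph{Nature} \textbf{600}, 625--629.

\bibitem[St{\o}rmer(1969)]{stormer}
St{\o}rmer, E. (1969), `Symmetric states of infinite tensor products of $C^*$-algebras', \emph{J. Funct. Anal.} \textbf{3}, 48--68.

\bibitem[Wolfe et~al.(2019)]{wsf}
Wolfe, E., Spekkens, R. W. \& Fritz, T. (2019), `The inflation technique for causal inference with latent variables', \emph{J. Causal Inference} \textbf{7}.

\bibitem[Wolfe et~al.(2021)]{wolfe}
Wolfe, E., Pozas-Kerstjens, A., Grinberg, M., Rosset, D., Ac\'in, A. \& Navascu\'es, M. (2021), `Quantum inflation: a general approach to quantum causal compatibility', \emph{Phys. Rev. X} \textbf{11}, 021043.

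\bibitem[Xu et~al.(2026)]{xkr}
Xu, X., Klep, I. \& Renou, M.-O. (2026), `Quantum inflation and source-transfer hierarchies are complete for tree networks', arXiv:2609.19310.

\end{thebibliography}
\end{document}
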